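\documentclass{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{innerthm}{Theorem}
\newenvironment{previewthm}[1]{\renewcommand\theinnerthm{#1}\innerthm}{\endinnerthm}
\newtheorem{innercor}{Corollary}
\newenvironment{previewcor}[1]{\renewcommand\theinnercor{#1}\innercor}{\endinnercor}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\operatorname{E}}
\newcommand{\Bin}{\operatorname{Bin}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\exc}{\operatorname{exc}}
\newcommand{\slack}{\operatorname{slack}}
\newcommand{\odd}{\operatorname{odd}}
\newcommand{\eps}{\varepsilon}

\title{Hamilton Cycles in Sparse Random Graphs\\with Given Degrees}
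\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Random graphs with prescribed degrees are a basic model of large networks. Their local properties are well understood, and every first-order property can be decided on them efficiently if the degrees are not too heavy-tailed. Less is known about global properties such as Hamiltonicity.

We consider degree distributions with minimum at least three and finite variance, and associate with each of them an explicit function $F$ on the unit interval. If $F>2$ on $(0,1)$, then the random graph is asymptotically almost surely Hamiltonian, and a Hamilton cycle can be found in polynomial time. If $F<2$ somewhere, then every cycle misses a constant fraction of the vertices.

This proves the conjecture that the random graph with $cn$ edges and minimum degree at least three is Hamiltonian for every $c>3/2$, where earlier work required $c>2.662\ldots$. It also settles Wormald's conjecture that random graphs with all degrees between $3$ and a constant $\Delta$ are Hamiltonian: it is true for $\Delta\le7$ and false for $\Delta\ge8$.
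\end{abstract}

\section{Introduction}

A large network is often summarized by its degrees. The random graph that has these degrees and no further structure is the usual point of comparison for real networks, and a natural input distribution for algorithms. One would like to read off from the degree distribution which properties this graph has and how hard they are to decide.

For local properties there is a general answer. Dreier, Kuinke and Rossmanith~\cite{DKR} decide every first-order property in almost linear expected time on a wide class of random graphs with power-law exponent at least three. They show that small subgraphs are close to forests outside a small core. They then cut the graph along boundaries, process the pieces separately, and treat the core by brute force. Their theorem does not cover properties that involve connectivity, because first-order logic cannot express them.

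In this work we turn to the Hamilton cycle problem. A positive fraction of vertices of degree two rules out a Hamilton cycle, since three of them will have a common neighbor. Minimum degree three removes this obstacle. Whether it is also enough is the subject of two long-standing conjectures.
\begin{itemize}
\item Let $G^{\delta\ge3}_{n,cn}$ be a uniformly random graph with $n$ vertices, $cn$ edges and minimum degree at least three. It was conjectured to be asymptotically almost surely (a.a.s.) Hamiltonian for every $c>3/2$; see~\cite{BCFF,Frieze,AF}.
\item Wormald~\cite{Wormald} conjectured the same for a random graph with any given degree sequence whose entries lie between $3$ and a constant; see also~\cite{MS}.
\end{itemize}
We give a criterion that decides Hamiltonicity for all degree distributions with minimum at least three and finite variance, apart from a boundary case. It proves the first conjecture and determines exactly when the second one holds.

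\subsection{Previous Work}

Robinson and Wormald~\cite{RW3,RW} proved that random $d$-regular graphs are a.a.s.\ Hamiltonian for $d\ge3$. Frieze, Jerrum, Molloy, Robinson and Wormald~\cite{FJMRW} find the cycle by sampling $2$-factors until one is connected. Both results rest on computing the variance of the number of Hamilton cycles.

For $G^{\delta\ge3}_{n,cn}$, Bollob\'as, Cooper, Fenner and Frieze~\cite{BCFF} proved Hamiltonicity for large $c$, and Frieze~\cite{Frieze} for $c\ge10$. The best bound known to us is $c>2.662\ldots$, due to Anastos and Frieze~\cite{AF}. This constant comes from the expansion of P\'osa rotations, as analyzed by Frieze and Pittel~\cite{FP}. Anastos~\cite{Afactor} obtained $2$-factors for all $c>3/2$.

The model also describes the $3$-core of the Erd\H{o}s--R\'enyi graph. Krivelevich, Lubetzky and Sudakov~\cite{KLS} showed that the $k$-core is Hamiltonian for $k\ge15$, and Anastos~\cite{Acore} extended this to $k\ge4$.

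For general degree distributions, Marinari and Semerjian~\cite{MS} studied long cycles with the non-rigorous cavity method. Salez~\cite{Salez} and Lelarge~\cite{Lelarge} computed rigorously, up to an error $o(n)$, the maximum size of a subgraph with given degree bounds. Our function $F$ comes from their formula. What we add is the step from an almost spanning subgraph of maximum degree two to a single spanning cycle.

\section{Our Results}

\subsection{Ample and Deficient Distributions}

\begin{definition}\label{def:model}
A \emph{degree model} with limit $D$ consists of a sequence $d_1,\dots,d_n\ge3$ with even sum for each of infinitely many $n$. We require that the degree of a uniformly random vertex converges in distribution to $D$, and that its second moment converges to $\E[D^2]<\infty$. By $G_n$ we denote a uniformly random simple graph with these degrees.
\end{definition}

This includes power laws with any exponent greater than three.

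\begin{definition}\label{def:F}
Let $\mu=\E[D]$. For $x,y\in[0,1]$ define
\[
h(x)=\E\min\bigl(2,\Bin(D,x)\bigr),\qquad
\Psi(x,y)=h(x)+h(y)-\mu xy,\qquad
F(y)=\max_{x\in[0,1]}\Psi(x,y).
\]
We call $D$ \emph{ample} if $F(y)>2$ for all $y\in(0,1)$, and \emph{deficient} if $F(y)<2$ for some $y$.
\end{definition}

We always have $F(0)=F(1)=2$. A distribution is thus neither ample nor deficient only if the minimum of $F$ is exactly $2$ and is also attained in the interior. We make no claim about this boundary case.

\subsection{Hamiltonicity}

\begin{previewthm}{\ref{thm:main}}
Consider a degree model with limit $D$.
\begin{itemize}
\item If $D$ is ample, then $G_n$ is a.a.s.\ Hamiltonian, and a randomized polynomial-time algorithm a.a.s.\ finds a Hamilton cycle.
\item If $D$ is deficient, then a.a.s.\ every cycle of $G_n$ has length at most $(\frac12\min F+o(1))n$.
\end{itemize}
\end{previewthm}

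Evaluating $F$ answers both questions from the introduction.

\begin{previewcor}{\ref{cor:bounded}}
If all degrees lie in $\{3,\dots,7\}$, then $G_n$ is a.a.s.\ Hamiltonian. If $14n/17$ vertices have degree $3$ and the others have degree $8$, then $G_n$ is a.a.s.\ not Hamiltonian.
\end{previewcor}

\begin{previewcor}{\ref{cor:core}}
For every $c>3/2$, the graph $G^{\delta\ge3}_{n,(c+o(1))n}$ is a.a.s.\ Hamiltonian. For every constant $c'$ above the threshold for the emergence of the $3$-core, the $3$-core of $G(n,c'/n)$ is a.a.s.\ Hamiltonian.
\end{previewcor}

\section{Techniques}

We use two ideas. The first, taken from~\cite{DKR}, is a union bound over small subgraphs in which hubs are counted separately, while every other vertex has degree at least two and is paid for by the second moment of the degrees. We let the threshold for being a hub depend on the size of the subgraph, so that the bound reaches sets of linear size. What remains is a bounded core around the short cycles, which we treat directly.

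The second idea is that a computation inside a graph with a boundary does not depend on what is later glued to that boundary. In~\cite{DKR} a similar principle appears as the Feferman--Vaught theorem and justifies replacing protrusions. Here we cut a small constant fraction of the edges and call their ends terminals. In the cut graph we choose a canonical spanning subgraph with degree one at the terminals and degree two elsewhere. This choice cannot see how the terminals were paired. Gluing the graph back together therefore adds a \emph{uniformly random} perfect matching.

The chosen subgraph could contain cycles, and no gluing can remove those. We exclude them by double counting. If we also cut an edge of such a cycle, the canonical subgraph does not otherwise change, and the new cut edge joins the two ends of one path. Under a uniform gluing, at most one cut edge does this in expectation. Hence the cycles have bounded total length, and cycles of bounded length belong to the core.

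We are left with a system of paths, which the gluing turns into a Hamilton cycle with probability $\Theta(n^{-1/2})$. By forcing a few random edges we obtain many different path systems for the same terminals. A second moment argument shows that one of them succeeds. The proof needs neither rotations nor the number of Hamilton cycles.

Section~\ref{sec:structure} contains the structure theorem. In Section~\ref{sec:extend} we deduce that sparse matchings extend to $2$-factors; only this step uses that $D$ is ample. Section~\ref{sec:cut} constructs the path systems and Section~\ref{sec:glue} analyzes the gluing. We prove the main theorem in Section~\ref{sec:main} and apply it in Section~\ref{sec:models}.

\section{Notations and Definitions}

\subsection{Graph Notation}

For disjoint vertex sets $S,T$ we write $e(S)$ for the number of edges inside $S$, $e(S,T)$ for the number of edges between $S$ and $T$, and $\vol(S)$ for the sum of the degrees in $S$. The \emph{excess} of $S$ is $\exc(S)=e(S)-|S|$. A vertex set is \emph{cyclic} if it induces a graph of minimum degree at least two. We fix $\gamma=1/20$.

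\subsection{The Configuration Model}

Fix a degree model with vertex set $V$. Give each vertex $v$ a list of $d_v$ \emph{stubs}, and let $m=\sum_vd_v$. From now on, $G$ is the multigraph defined by a uniformly random perfect matching of the stubs. We put
\[
\sigma=\sup_n\frac1n\sum_vd_v^2,\qquad
\nu=\sup_n\frac1m\sum_vd_v^2,\qquad
\theta(x)=\sup_n\frac1n\sum_{v:\,d_v>x}d_v^2 .
\]
By Definition~\ref{def:model}, $\sigma$ and $\nu$ are finite and $\theta(x)\to0$ as $x\to\infty$. The Cauchy--Schwarz inequality gives $\vol(S)\le\sqrt{\sigma n|S|}$.

We use two standard facts. First, $G$ is simple with probability bounded away from zero~\cite{Janson}, and conditioned on this it is distributed as $G_n$. Second, $G$ converges locally in probability to the unimodular Galton--Watson tree with degree distribution $D$~\cite{Hofstad}. In particular, for fixed $r$, the ball of radius $r$ around a random vertex or stub is a.a.s.\ a tree and its size is bounded in probability. It follows that $G$ a.a.s.\ has only $o(n)$ disjoint cycles.

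For an inner vertex $v$ of a path, or a vertex $v$ of a cycle, the \emph{leg} at $v$ is the edge containing the first stub of $v$ that the path or cycle does not use.

\subsection{Degree-Constrained Subgraphs}

For a graph $H$ and $f\colon V(H)\to\mathbf N$, an \emph{$f$-factor} is a spanning subgraph with degrees $f$. For disjoint $S,T\subseteq V(H)$ let
\[
\slack_{H,f}(S,T)=f(S)-f(T)+\sum_{v\in T}\deg_{H-S}(v).
\]
Let $\odd(S,T)$ be the number of components $C$ of $H-S-T$ for which $f(C)+e(C,T)$ is odd.

\begin{proposition}[Tutte~\cite{Tutte}]\label{prop:tutte}
$H$ has an $f$-factor if and only if $\slack_{H,f}(S,T)-\odd(S,T)\ge0$ for all disjoint $S,T$. This difference always has the parity of $f(V(H))$.
\end{proposition}

We also need the following case of a theorem of Lelarge, which extends the result of Salez~\cite{Salez} for constant capacities.

\begin{proposition}[\cite{Lelarge}]\label{prop:cavity}
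Consider bipartite graphs with $n$ vertices on each side and vertex capacities in $\{1,2\}$. Suppose that they converge locally to the unimodular Galton--Watson tree in which degree and capacity have joint law $(D',\Gamma)$ on both sides, and that their average degree tends to $\mu'=\E[D']\in(0,\infty)$. Put
\[
\tilde h(x)=\E\min(\Gamma,\Bin(D',x)),\qquad \tilde g=\tilde h'/\mu'.
\]
Then the maximum number of edges of a subgraph whose degrees respect the capacities, divided by $n$, converges to
\[
\inf_{x\in[0,1]}\Bigl(\tilde h(\tilde g(x))+\E\bigl[\Gamma\,\mathbf 1\{\Bin(D',x)>\Gamma\}\bigr]\Bigr).
\]
\end{proposition}

The second summand equals $\tilde h(x)-\mu'x\tilde g(x)$, and $\tilde h$ is concave. The limit is therefore
\begin{equation}\label{eq:minmax}
\min_{y\in\tilde g([0,1])}\ \max_{x\in[0,1]}\ \bigl(\tilde h(x)+\tilde h(y)-\mu'xy\bigr).
\end{equation}
For random graphs that converge locally in probability, the conclusion holds in probability. Since $D\ge3$, the function $g=h'/\mu$ is a continuous decreasing bijection of $[0,1]$. So for $(D',\Gamma)=(D,2)$ the limit is $\min F$.

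\section{Structure Theorem for the Configuration Model}\label{sec:structure}

In this section we show that small sets are almost forests and that a sparse random set of edges cannot concentrate on their cycles. \emph{Mark} each edge of $G$ independently with a fixed probability $p$. A vertex is \emph{dirty} if it meets a marked edge, and \emph{clean} otherwise. For a fixed integer $L\ge3$, a cycle is \emph{short} if its length is between $3$ and $L$, and \emph{long} if its length exceeds $L$. The \emph{core} $K$ consists of the vertices at distance at most one from a short cycle.

\begin{theorem}\label{thm:structure}
There is $\kappa\in(0,1/2)$, and for every $\eps>0$ there is $p_0>0$, such that for all $p\le p_0$ and all $L$ the following hold with probability at least $1-\eps-o(1)$.
\begin{enumerate}
\item[(S1)] Every set $W$ with $|W|\le\kappa n$ has $\exc(W)\le\gamma|W|$.
\item[(S2)] Every set of positive excess has more than $2L+1+|K|/\gamma$ vertices.
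\item[(S3)] Every cyclic set $W$ contains at most $\gamma|W|$ dirty vertices.
\item[(S4)] Every short cycle has a leg with two clean ends.
\end{enumerate}
Properties (S1) and (S2) hold a.a.s.
\end{theorem}

It will be important that $p_0$ does not depend on $L$.

\subsection{Bounding Probabilities of Subgraphs}

The first lemma is our version of the union bound in~\cite[Section~5]{DKR}. The set $A$ contains the hubs.

\begin{lemma}\label{lem:count}
Let $1\le s\le n/2$, $s\le k\le2s$ and $B\ge1$. Put $z=\sqrt{Bs/n}$ and $A=\{v:d_v>1/z\}$, and assume $B\theta(1/z)\le\gamma/2$. Then $|A|\le\gamma s/2$.

Moreover, let $a_v\ge1$ be numbers with $\sum_va_vd_v^2\le2\sigma n$, and give a subgraph $H$ the weight $\prod_{v\in V(H)\setminus A}a_v$. The subgraphs of $G$ with $s$ vertices, $k$ edges and minimum degree at least two have expected total weight at most $C^sB^{s-k}$, where $C=32\mathrm e^2\sigma$.
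\end{lemma}
\begin{proof}
We have $|A|\le z\vol(A)\le z^2n\theta(1/z)\le\gamma s/2$. For $v\notin A$ we have $\sum_{i\ge2}\binom{d_v}{i}z^i\le(d_vz)^2$. The possible sets of $2k$ stubs therefore have total weight at most
\[
z^{-2k}(1+z)^{\vol(A)}\sum_{j\le s}\frac1{j!}\Bigl(\sum_va_vd_v^2z^2\Bigr)^j
\le z^{-2k}\,\mathrm e^s\,(2\mathrm e\sigma B)^s .
\]
Each set can be paired in at most $(4s)^k$ ways, and each pairing occurs with probability at most $(m-2k)^{-k}\le n^{-k}$. Finally, $z^{-2k}(4s/n)^k\le16^sB^{-k}$.
\end{proof}

\begin{lemma}\label{lem:legs}
Let each vertex $v$ be \emph{bad} with probability $b_v$, independently of the other vertices and of $G$. Put $\beta=m^{-2}\sum_{v,w}d_v^2d_w(b_v+b_w)$, and fix $\ell$ and $I\subseteq\{1,\dots,\ell\}$.

Consider either the cycles $v_1\dots v_\ell$, or the paths $v_0\dots v_{\ell+1}$ that begin with a given stub. Among them, count those whose legs lead to distinct new vertices and whose leg at $v_i$ has a bad end for every $i\in I$. The expected count is at most $(1+o(1))\beta^{|I|}\nu^{\ell-|I|}$.
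\end{lemma}
\begin{proof}
For each $i\le\ell$ choose $v_i$ with two stubs, and the other end of its leg with one stub. This prescribes $2\ell$ pairs of stubs, which occur with probability $(1+o(1))m^{-2\ell}$. The last edge of a path is then determined. Summing over the choices gives a factor of at most $\beta$ for $i\in I$ and at most $\nu$ otherwise.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Let $B_0=(2C)^{1/\gamma}$. Choose $\kappa$ so small that Lemma~\ref{lem:count} applies with $B=B_0$ for all $s\le\kappa n$. For fixed $s$, it applies with arbitrarily large $B$ once $n$ is large.

\emph{(S1).} A minimal subgraph with $s$ vertices and $k>(1+\gamma)s$ edges has minimum degree at least two and $k=\lfloor(1+\gamma)s\rfloor+1\le2s$. With $a_v=1$, the expected number of these subgraphs is at most $2^{-s}$ for $s\le\kappa n$, and it tends to zero for each fixed $s$. The sum over $s$ thus tends to zero.

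\emph{(S2).} The same argument with $k=s+1$ shows that, for each fixed $s_0$, a.a.s.\ no set of at most $s_0$ vertices has positive excess. It remains to see that $|K|$ is bounded in probability. The expected number of short cycles is bounded, and the expected number of those that contain a vertex of degree above $x$ is $O(\theta(x))$.

\emph{(S3).} We may generate the marks by selecting each stub with probability $\sqrt p$ and marking an edge if both its stubs are selected. Call a vertex bad if it has a selected stub. Every dirty vertex is bad, and vertices are bad independently of each other and of $G$, with $b_v\le\min(1,\sqrt p\,d_v)$.

Fix $\Lambda>1$ and put $a_v=1+(\Lambda-1)b_v$. For small $p$ we have $\sum a_vd_v^2\le2\sigma n$. Assume (S1). A cyclic set of size $s\le\kappa n$ spans between $s$ and $2s$ edges. If it violates (S3), it has at least $\gamma s/2$ bad vertices outside $A$. By Markov's inequality and Lemma~\ref{lem:count} with $B=B_0$, such a set exists with probability at most
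\[
\sum_{s\ge1}(s+1)\,C^s\Lambda^{-\gamma s/2}.
\]
This is below $\eps/2$ for large $\Lambda$. Larger sets satisfy (S3) because, for small $p$, there are a.a.s.\ at most $\gamma\kappa n$ dirty vertices.

\emph{(S4).} By (S2), the legs of a short cycle lead to distinct new vertices. As $p\to0$, the quantity $\beta$ in Lemma~\ref{lem:legs} tends to zero uniformly in $n$. So (S4) fails with probability at most $\sum_{\ell\ge3}\beta^\ell+o(1)\le\eps/2+o(1)$.
\end{proof}

\subsection{Large Sets}

The next lemma says that $G$ is far from disconnected and far from bipartite.

\begin{lemma}\label{lem:mix}
For every $\alpha>0$ there is $c>0$ such that a.a.s.\ the following holds. For every partition $V=V_1\cup V_2\cup V_3$ with all $|V_i|\le(1-\alpha)n$ and every map $\tau\colon\{1,2,3\}\to\{1,2,3\}$, at least $cn$ stubs lie in some $V_i$ and are matched outside $V_{\tau(i)}$.
\end{lemma}
\begin{proof}
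Let $x_im=\vol(V_i)$, and let $x_{ij}m$ be the number of stubs of $V_i$ matched into $V_j$. By Stirling's formula, given values of $x_{ij}$ occur with probability at most
\[
n^{O(1)}\exp\Bigl(\frac m2\sum_{i,j}x_{ij}\log\frac{x_i}{x_{ij}}\Bigr)\prod_i x_i^{\vol(V_i)/2}.
\]
If the conclusion fails, the exponential factor is at most $\mathrm e^{\zeta n}$, where $\zeta\to0$ as $c\to0$. Since all degrees are at least three, the product, summed over all partitions with given $x_1,x_2,x_3$, is at most
\[
\Bigl(\sum_ix_i^{3/2}\Bigr)^n\le(\max_ix_i)^{n/2}\le(1-3\alpha n/m)^{n/2}.
\]
There are polynomially many values of $(x_{ij})$, so a small $c$ suffices.
\end{proof}

\section{Extending Matchings to 2-Factors}\label{sec:extend}

Throughout this section $D$ is ample. Our goal is Theorem~\ref{thm:extend}, which states that every sufficiently scattered matching lies in a $2$-factor. We verify Tutte's condition for large sets using $F$, and for small sets using the structure theorem.

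\subsection{Large Sets Have Linear Slack}

\begin{lemma}\label{lem:slack}
For every $\alpha>0$ there is $c>0$ such that a.a.s.\ $\slack_{G,2}(S,T)\ge cn$ for all disjoint $S,T$ with $|S|+|T|\ge\alpha n$.
\end{lemma}
\begin{proof}
The bipartite double cover of $G$ has a left and a right copy of $V$. For each edge $uv$ it joins the left copy of each end to the right copy of the other. It has the same local limit as $G$.

We perturb it with a small parameter $\eta$. Independently, each edge is \emph{charged} with probability $\eta$, \emph{dropped} with probability $\eta$, and kept otherwise. Charged and dropped edges are removed. A vertex gets capacity $1$ if it met a charged edge and capacity $2$ otherwise. Let $Y$ be the maximum size of a subgraph that respects the capacities.

\emph{Lower bound on $Y$.} Proposition~\ref{prop:cavity} applies with $\mu'=(1-2\eta)\mu$. Write $\hat x=\eta+(1-2\eta)x$. If a vertex has $i$ charged edges and capacity $\Gamma$, then $\min(\Gamma,j)\ge\min(2,i+j)-i$ for all $j$. Hence $\tilde h(x)\ge h(\hat x)-\mu\eta$, and
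\[
\tilde h(x)+\tilde h(y)-\mu'xy\ \ge\ \Psi(\hat x,\hat y)-\mu\eta-\mu\eta\,(1-\hat x-\hat y+2\hat x\hat y)-O(\eta^2).
\]
Given $y$, let $\hat x$ be the point of $[\eta,1-\eta]$ closest to $g^{-1}(\hat y)$. The derivative of $\Psi(\cdot,\hat y)$ is $\mu(g-\hat y)$, so $\Psi(\hat x,\hat y)\ge F(\hat y)-o(\eta)$ uniformly in $y$.

The last bracket is close to zero if $\eta$ is small and $\hat y$ is close to $0$ or $1$, because $g^{-1}(0)=1$ and $g^{-1}(1)=0$. For all other $\hat y$, ampleness bounds $F(\hat y)-2$ away from zero. Thus \eqref{eq:minmax} is at least $2-\mu\eta-o(\eta)$. Since $Y\le2n$, a.a.s.
\begin{equation}\label{eq:lower}
\E[Y\mid G]\ge(2-\mu\eta-o(\eta))\,n .
\end{equation}

\emph{Upper bound on $Y$.} Let $a$ be the number of stubs of $T$ matched outside $S$, and $b$ the number of stubs of $S$ matched outside $T$. Then $\vol(V\setminus T)+\vol(S)=m+b-a$.

The number $Y$ is at most the total capacity of $V\setminus T$ on the left and of $S$ on the right, plus the number of kept edges that meet neither set. A copy of $v$ has expected capacity at most $2-\eta d_v+\eta^2d_v^2/2$. Therefore
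\begin{align*}
\E[Y\mid G]&\le2(n-|T|+|S|)-\eta(m+b-a)+\eta^2\sigma n+(1-2\eta)a\\
&=2n-\eta m+\slack_{G,2}(S,T)-\eta(a+b)+\eta^2\sigma n .
\end{align*}
Together with \eqref{eq:lower}, this gives $\slack_{G,2}(S,T)\ge\eta(a+b)-o(\eta)n$ for all $S,T$ at once.

It remains to bound $a+b$ from below by a multiple of $n$ that does not depend on $\eta$. We may assume $\alpha\le1/\sigma$. If $S$ or $T$ has more than $(1-\alpha)n$ vertices, its complement has volume at most $n$, and $a+b\ge m-2n\ge n$. Otherwise apply Lemma~\ref{lem:mix} to $S$, $T$ and the rest, with $\tau$ exchanging $S$ and $T$ and fixing the rest. It counts at most $2(a+b)$ stubs.
\end{proof}

\subsection{Tutte's Condition}

Given a matching $J$, call a vertex \emph{pinned} if $J$ covers it.

\begin{theorem}\label{thm:extend}
There is $\xi>0$ such that a.a.s.\ the following holds if $G$ is simple. Let $J$ be any matching of $G$ with at most $\xi n$ edges such that
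\begin{enumerate}
\item[(J1)] every cyclic set $W$ of positive excess has at most $2\gamma|W|$ pinned vertices, and
\item[(J2)] every cycle has at least two unpinned vertices.
\end{enumerate}
Then $G$ has a $2$-factor that contains $J$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:mix} there is $c_1>0$ such that a.a.s.\ at least $c_1n$ edges leave every set whose size is between $\kappa n/2$ and $(1-\kappa/2)n$. Choose $\alpha\le\kappa/2$ with $\sqrt{\sigma\alpha}\le c_1/3$. Let $c$ be the constant of Lemma~\ref{lem:slack} for this $\alpha$, and put $\xi=\min(c/5,c_1/3)$. We also assume (S1).

Let $H=G-J$. Put $f=1$ on pinned vertices and $f=2$ elsewhere, so that $\deg_H\ge f+1$. We need an $f$-factor of $H$. All edge counts below refer to $H$. Write
\[
\Theta(S,T)=\slack_{H,f}(S,T)-\odd(S,T).
\]
This number is even by Proposition~\ref{prop:tutte}. Suppose that $\Theta(S,T)<0$, and choose such a pair with $T$ minimal.

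The set $T$ is independent. Indeed, suppose that $v\in T$ has a neighbor in $T$. Then $v$ is adjacent to at most $\deg_{H-S}(v)-1$ components of $H-S-T$. Removing $v$ from $T$ thus raises $\Theta$ by at most $f(v)-1\le1$. By parity it does not raise $\Theta$ at all, which contradicts minimality.

\emph{Case 1: $|S|+|T|\ge\alpha n$.} Let $C$ be a bipartite component counted by $\odd(S,T)$, with sides $C_1,C_2$. Adding $C_1$ to $S$ and $C_2$ to $T$ changes the slack by
\[
f(C_1)-f(C_2)-e(C_1,T)+e(C_2,T).
\]
This number is odd and changes sign when the sides are exchanged. So one of the two choices lowers the slack by at least one. We make this choice for all such components and obtain a pair $S',T'$. The changes add up, since no edges join different components.

The non-bipartite components contain disjoint cycles, so there are $o(n)$ of them. Lemma~\ref{lem:slack} now gives
\[
\Theta(S,T)\ge\slack_{H,f}(S',T')-o(n)\ge\slack_{G,2}(S',T')-4|J|-o(n)>0 .
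\]

\emph{Case 2: $|S|+|T|<\alpha n$.} At most $\vol(S\cup T)+|J|<c_1n$ edges of $G$ leave any union of components of $H-S-T$. So no such union has size between $\kappa n/2$ and $(1-\kappa/2)n$. Hence one component has more than $(1-\kappa/2)n$ vertices. Let $U$ be its complement, and let $C$ range over the other components.

Write $u(X)$ for the number of unpinned vertices in $X$, and $\partial C=e(C,S\cup T)$. We have $f(S)=|S|+u(S)$ and $e(U)\ge e(S,T)+\sum_C(e(C)+\partial C)$. Using $\deg_H-f\ge1$ on $T$, we get
\[
\Theta(S,T)\ge u(S)+\sum_C\bigl(e(C)+\partial C-|C|-1\bigr)-\exc(U)-1 .
\]
Summing degrees over $C$ gives $2e(C)+\partial C\ge2|C|+u(C)$. The summand for $C$ is therefore at least $(u(C)+\partial C)/2-1$.

We claim that this is at least $u(C)/4$. That is clear if $\partial C\ge2$. If $\partial C\le1$, then $C$ contains a cycle, so $u(C)\ge2$ by (J2), and the degree sum shows $\exc(C)>0$. The $2$-core of $C$ then has positive excess and at least four vertices. By (J1), $u(C)\ge4$, which proves the claim. Hence
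\[
\Theta(S,T)\ge\tfrac14u(U\setminus T)-\exc(U)-1 .
\]
Let $W$ be the union of those components of the $2$-core of $H[U]$ that have positive excess. By (S1), $\exc(U)\le\exc(W)\le\gamma|W|$. Since $T$ is independent, $2|W\cap T|\le e(W)\le(1+\gamma)|W|$. By (J1),
\[
u(U\setminus T)\ge\Bigl(\frac{1-\gamma}2-2\gamma\Bigr)|W|\ge4\gamma|W| .
\]
Thus $\Theta(S,T)\ge-1$, and by parity $\Theta(S,T)\ge0$. Both cases are contradictory.
\end{proof}

\section{Cutting the Graph into Paths}\label{sec:cut}

We now describe one \emph{round} of the algorithm and show that it usually covers the graph by paths. A round has parameters $\rho,\delta\in(0,1)$ and $L$. We fix an order on all pairs of stubs, and we compare two subgraphs at the first pair on which they differ.

\begin{enumerate}
\item Color each edge of $G$ red with probability $\rho$. Let $Q$ be the set of red edges that are not loops and meet no other red edge. The ends of these edges are the \emph{terminals}. The \emph{cut graph} $H$ is $G-Q$, together with its red colors.
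\item Color each edge blue with probability $\delta$, independently of step~1. Let $P$ be the set of blue edges that are not loops and whose ends meet no red edge and no other blue edge. An edge counts as marked if it is red or blue.
\item Consider the union of the short cycles of $H$. For each of its components, add to $P$ the first edge of $H$ that has two clean ends, exactly one of them in the component, if such an edge exists.
\item Let $Z$ be the first subgraph of $H$ that contains $P$, has degree one at the terminals, and has degree two elsewhere. If it exists, output the $2$-factor $Z\cup Q$.
\end{enumerate}

A round takes polynomial time. The edges on short cycles are found by breadth-first search, and $Z$ is found edge by edge with an $f$-factor algorithm.

The round is \emph{valid} if $Z$ exists and contains no cycle. In this case $Z$ consists of $t=|Q|$ paths, whose ends define a perfect matching $M$ of the terminals. The output is then a Hamilton cycle if and only if $M\cup Q$ is a single cycle.

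\begin{lemma}\label{lem:uniform}
The cut graph and its blue edges determine $Z$. Conditioned on them, $Q$ is a uniformly random perfect matching of the terminals.
\end{lemma}
\begin{proof}
The terminals are the vertices with an unmatched stub in $H$. Blue colors on $Q$ have no effect, so steps 2--4 use only the stated data. Each terminal has exactly one red stub. Hence every way of pairing these stubs by red edges leads to the same cut graph, and all these outcomes are equally likely.
\end{proof}

Call an edge \emph{free} if it is not a loop and both its ends are clean and lie outside the core $K$.

\begin{lemma}\label{lem:switch}
The expected number of free edges on cycles of $Z$ is at most $1/\rho$. Here the number is zero if $Z$ does not exist.
\end{lemma}
\begin{proof}
Let $\omega$ be an outcome, consisting of $G$ and the colors, and let $e$ be a free edge on a cycle of $Z$. Obtain $\omega'$ by coloring $e$ red. Then $\Pr[\omega']\ge\rho\Pr[\omega]$.

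Since both ends of $e$ were clean, $Q$ becomes $Q+e$ and step~2 is unaffected. Since they lie outside $K$, step~3 is unaffected. Adding $e$ maps the candidates in step~4 for $\omega'$ bijectively to those candidates for $\omega$ that contain $e$, and it preserves their order. So the subgraph chosen for $\omega'$ is $Z-e$. In $\omega'$, the cut edge $e$ therefore joins the two ends of one path.

The map $(\omega,e)\mapsto(\omega',e)$ is injective. By Lemma~\ref{lem:uniform}, the conditional expected number of cut edges that join the two ends of one path is at most $t/(2t-1)\le1$.
\end{proof}

\begin{lemma}\label{lem:valid}
Let $D$ be ample and $\eps>0$. There is $p_1>0$ such that, whenever $\rho+\delta\le p_1$ and $L\ge\max(3,2/(\eps\rho))$,
\[
\Pr[G\text{ is simple and the round is not valid}]\le2\eps+o(1).
\]
\end{lemma}
\begin{proof}
Let $p_1\le p_0$, and assume that $G$ is simple and satisfies (S1)--(S4). By (S2), short cycles are induced and have pairwise distance at least three. Also by (S2), at most a $\gamma$-fraction of a set of positive excess lies in $K$. The same is true for a long cycle: if it meets $K$, then adding at most $L$ vertices gives a set of positive excess, so its length exceeds $|K|/\gamma$.

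By (S4), step~3 selects an edge leaving each short cycle of $H$, and $J=Q\cup P$ is a matching. Every pinned vertex is dirty or lies in $K$. Together with (S3), this gives (J1), as well as (J2) for long cycles. A short cycle has at least three clean vertices by (S3), and step~3 pins at most one of them, so (J2) holds for it too. For small $p_1$, a.a.s.\ $|J|\le\xi n$. By Theorem~\ref{thm:extend}, $Z$ exists.

No short cycle is a component of $Z$, because $Z$ contains an edge leaving it. On a long cycle, at most a $2\gamma$-fraction of the vertices is dirty or in $K$, so the cycle has at least $L/2$ free edges. By Lemma~\ref{lem:switch} and Markov's inequality, $Z$ has such a cycle with probability at most $2/(\rho L)\le\eps$.
\end{proof}

\section{Gluing the Paths}\label{sec:glue}

Let $M$ be a fixed perfect matching and $Q$ a uniformly random one on $2t$ points. Exposing $Q$ edge by edge shows that $M\cup Q$ is a single cycle with probability
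\[
\pi_t=\prod_{i=2}^t\frac{2i-2}{2i-1}=\Theta(t^{-1/2}).
\]
In this section we show that two independent blue colorings of the same cut graph succeed almost independently.

\subsection{Two Fixed Matchings}

The contraction used in the next proof is standard in the enumeration of matchings and maps; see~\cite{GJ} for that setting. Kim and Wormald~\cite{KW} studied related questions for several random matchings.

\begin{lemma}\label{lem:two}
Fix $\zeta<1$. Let $M,M'$ be perfect matchings on $2t$ points with at most $\zeta t$ common edges. Then $M\cup Q$ and $M'\cup Q$ are both single cycles with probability at most $((1-\zeta)^{-1/2}+o(1))\,\pi_t^2$, uniformly as $t\to\infty$.
\end{lemma}
\begin{proof}
The probability depends only on the partition $\lambda$ of $t$ formed by the half-lengths of the cycles of $M\cup M'$. Parts of size one are the common edges. Write the probability as $\Phi(\lambda)/(2t-1)$, and call $\lambda$ \emph{proper} if it has no part of size one.

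\emph{A recursion.} Let $t\ge2$, and let $v$ lie in a smallest part, of size $a$. Its partner $w$ in $Q$ must differ from $M(v)$ and $M'(v)$. Given $w$, delete $v$ and $w$, and join their former partners in $M$ and likewise in $M'$. This gives an equivalent instance of size $t-1$. There are three possibilities.
\begin{itemize}
\item For $2(t-a)$ choices, $w$ lies in another part, of size $b$ say. The two parts merge into one of size $a+b-1$.
\item For $a-1$ choices, $w$ is at even distance from $v$. The part shrinks to size $a-1$.
\item For each $i\in\{1,\dots,a-2\}$, one choice splits the part into sizes $i$ and $a-1-i$.
\end{itemize}
A uniformly random admissible $w$ defines a Markov chain $\lambda=\lambda_t,\lambda_{t-1},\dots$, and
\begin{equation}\label{eq:rec}
\Phi(\lambda_t)=\E\,\Phi(\lambda_{t-1})\quad\text{if }a\ge2,\qquad
\Phi(\lambda_t)=\frac{2t-2}{2t-3}\,\Phi(\lambda_{t-1})\quad\text{if }a=1 .
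\end{equation}
In the second case the step just removes a part of size one. Removing at most $\zeta t$ such parts costs a factor of at most $(1-\zeta)^{-1/2}+o(1)$. It thus suffices to show that $\Phi(\lambda)\le(2t-1)\pi_t^2+o(1)$ for proper $\lambda$.

\emph{$\Phi$ is bounded on proper partitions.} From a proper partition, at most two of the $2t-3$ choices create parts of size one. They create at most two such parts, and the next steps remove them. By \eqref{eq:rec}, the maximum of $\Phi$ over proper partitions of size at most $t$ exceeds the maximum for $t-1$ by a factor of at most $1+O(t^{-2})$. So it is bounded. Moreover, $\lambda_i$ is improper with probability $O(1/i)$, and therefore
\begin{equation}\label{eq:mart}
\Phi(\lambda)=\E\,\Phi(\lambda_k)+O(1/k)\qquad\text{for proper }\lambda\text{ and }5\le k\le t .
\end{equation}

\emph{The chain forgets its start.} Let $k\ge50$ and $t\ge10k$, and let $\lambda$ be proper. If the current partition has $j$ parts, the next step merges with probability at least $1-1/j$ and splits with probability at most $1/(2j)$. Treating $j\ge10$ and $j<10$ separately, we see that the new number $j'$ of parts satisfies $\E[1.1^{j'}]\le0.93\cdot1.1^j+3$.

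Initially $j\le t/2$, and size $k+50$ is reached after at least $0.8t$ steps. At that time
\[
\E[1.1^j]\le0.93^{0.8t}\,1.1^{t/2}+43\le44,
\]
so $j\le50$ with probability at least $1/2$. In each of the next $50$ steps, with probability at least $1/2$, two parts merge or the only part shrinks. Hence $\lambda_k$ has a single part with probability at least $c=2^{-51}$.

Let $\Phi^+$ and $\Phi^-$ be the upper and lower limits of $\Phi$ over proper partitions of growing size. The value $\Phi(\lambda_k)$ is within $O(1/k)$ of the value of a proper partition of size at least $k-2$. Apply \eqref{eq:mart} to two starting partitions and cancel the common mass $c$. Letting $t$ and then $k$ tend to infinity gives $\Phi^+-\Phi^-\le(1-c)(\Phi^+-\Phi^-)$. So $\Phi^+=\Phi^-$.

\emph{The limit.} If $M'$ is uniformly random, then $\E\,\Phi(\lambda)=(2t-1)\pi_t^2$. Such an $M'$ a.a.s.\ shares at most $\sqrt t$ edges with $M$, and then $\Phi(\lambda)\ge\Phi^--o(1)$ by \eqref{eq:rec}. Hence $\Phi^+=\Phi^-\le(2t-1)\pi_t^2+o(1)$.
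\end{proof}

\subsection{Different Colorings Give Different Paths}

\begin{lemma}\label{lem:diverse}
Let $\eps\le1/10$ and $\delta\in(0,1)$. For all sufficiently small $\rho$ and all $L$, with probability at least $1-\eps-o(1)$, the cut graph $H$ satisfies $t\ge\rho n$ and has the following property. Given $H$, the probability that two independent blue colorings both give valid rounds, and that their matchings have more than $5\eps t$ common edges, is $O(1/n)$.
\end{lemma}
\begin{proof}
Choose $\Delta$ so large that $16\beta\nu\le1$ in Lemma~\ref{lem:legs}, when the bad vertices are those of degree above $\Delta$. Call a leg \emph{light} if both its ends have degree at most $\Delta$. Let $r$ be a large even integer, chosen before $\rho$, and put $r'=r+2+\lceil1/(\eps\rho)\rceil$. A stub of a red edge, at a vertex $v_0$, is \emph{good} if
\begin{enumerate}
\item[(i)] the ball of radius $r'$ around $v_0$ in $G$ is a tree,
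\item[(ii)] no other red edge has an end within distance $r+1$ of $v_0$, and
\item[(iii)] every path $v_0\dots v_{r+1}$ has at least $r/2$ light legs.
\end{enumerate}
Take a uniformly random stub and condition on its edge being red. Condition (i) fails with probability $o(1)$. The expected degree of $v_0$ is at most $\nu$, so by Lemma~\ref{lem:legs}, (iii) fails with probability at most $\nu2^r(\beta\nu)^{r/2}+o(1)\le\nu2^{-r}+o(1)$. By local convergence, the limiting probability that (ii) fails tends to zero with $\rho$.

For large $r$ and small $\rho$, the expected number of red stubs that are not good is thus at most $\eps^2\rho n$. With probability at least $1-\eps$ there are at most $\eps\rho n$ of them. A.a.s.\ there are at least $(3/2-o(1))\rho n$ red edges, and those with two good stubs belong to $Q$. Hence $t\ge\rho n$, and all but $\eps t$ terminals have a good stub.

Fix the first blue coloring and its path system $Z$. Choose one end of each path, and call the path good if the red stub at this end is good. By (i) and (ii), a good path has at least $r+1$ edges, and its first $r$ legs meet no red edge. At least $r/4$ of these legs are light and have indices of the same parity.

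Under the second coloring, each of these legs enters $P$ in step~2 with probability at least $\delta(1-\delta)^{2\Delta}$. These events are independent by (i). If one of them occurs, the path is not contained in the second path system $Z'$. For large $r$, the probability that none occurs is at most $\eps$.

For each path, this event depends on boundedly many edges, and each edge matters to at most $2(\Delta+1)$ paths. By Chebyshev's inequality, with probability $1-O(1/n)$, at most $2\eps t$ good paths are contained in $Z'$.

Now consider a common edge of the two matchings. At most $\eps t$ of these come from paths of $Z$ that are not good. At most $2n/r'\le2\eps t$ come from a path longer than $r'$ in $Z$ or in $Z'$. In all other cases the two paths coincide by (i), which happens at most $2\eps t$ times.
\end{proof}

\section{Hamiltonicity}\label{sec:main}

We can now combine the previous sections.

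\begin{theorem}\label{thm:main}
Consider a degree model with limit $D$.
\begin{itemize}
\item If $D$ is ample, then $G_n$ is a.a.s.\ Hamiltonian, and a randomized polynomial-time algorithm a.a.s.\ finds a Hamilton cycle.
\item If $D$ is deficient, then a.a.s.\ every cycle of $G_n$ has length at most $(\frac12\min F+o(1))n$.
\end{itemize}
\end{theorem}
\begin{proof}
A cycle of length $\ell$ lifts to a subgraph of the double cover with $2\ell$ edges and maximum degree two. The second statement thus follows from Proposition~\ref{prop:cavity}.

Let $D$ be ample and fix $\eps\le1/10$. Choose $\delta$, then $\rho$, and then $L$, such that Lemmas~\ref{lem:valid} and~\ref{lem:diverse} apply and $1/\delta$ and $1/\rho$ are integers. Let $q$ be the conditional probability, given the cut graph $H$, that the round is valid. By Lemma~\ref{lem:valid},
\[
\Pr[G\text{ is simple and }q<1/2]\le4\eps+o(1).
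\]

Fix a cut graph that has $q\ge1/2$ and satisfies the conclusion of Lemma~\ref{lem:diverse}. For a gluing $Q$, let $X(Q)$ be the probability over the blue coloring that the round is valid and outputs a Hamilton cycle. By Lemma~\ref{lem:uniform}, $\E X=q\pi_t$. The square $X(Q)^2$ is the probability that two independent blue colorings both succeed. Lemmas~\ref{lem:two} and~\ref{lem:diverse} give
\[
\E X^2\le q^2\bigl((1-5\eps)^{-1/2}+o(1)\bigr)\pi_t^2+O(\pi_t/n)\le(1+5\eps+o(1))(\E X)^2 .
\]
By Chebyshev's inequality, $X\ge\pi_t/4$ with probability at least $1-20\eps-o(1)$.

Altogether, the probability that $G$ is simple and $X<c/\sqrt n$ is at most $25\eps+o(1)$, for an absolute constant $c>0$. Recall that $G$ is simple with probability bounded away from zero. By Markov's inequality over the red coloring, with probability $1-O(\eps)-o(1)$ the graph $G_n$ is such that a round with fresh colors outputs a Hamilton cycle with probability at least $c/(2\sqrt n)$.

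The algorithm runs $n$ rounds for each triple of integers $1/\rho,1/\delta,L\le\log n$. It takes polynomial time and does not depend on $\eps$. It fails with probability $O(\eps)+o(1)$ for every $\eps>0$, and hence with probability $o(1)$.
\end{proof}

\section{Implications for Various Graph Models}\label{sec:models}

To show that a distribution is ample, it is often enough to evaluate $\Psi$ on the line $x+y=1$. There $\Psi=2+\E[\psi_D]$, where, with $w=xy\le1/4$,
\[
\psi_k=2-2(x^k+y^k)-kw\,(x^{k-2}+y^{k-2}+1).
\]
Expanding gives
\begin{equation}\label{eq:psi}
\psi_3=0,\quad\psi_4=4w^2,\quad\psi_5=5w^2,\quad\psi_6=6w^2-8w^3,\quad\psi_7=7w^2-21w^3 .
\end{equation}

\subsection{Bounded Degrees}

\begin{corollary}\label{cor:bounded}
If all degrees lie in $\{3,\dots,7\}$, then $G_n$ is a.a.s.\ Hamiltonian. If $14n/17$ vertices have degree $3$ and the others have degree $8$, then $G_n$ is a.a.s.\ not Hamiltonian.
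\end{corollary}
\begin{proof}
For the first statement we may pass to a subsequence along which the degree distribution converges. If $\Pr[D>3]>0$, then $D$ is ample by \eqref{eq:psi}. If $D=3$, then $h(x)=3x-x^3$. For $0<y<1$ and $x=1-y$ we then have $\Psi=2$ and $\partial\Psi/\partial x=3xy>0$, so again $F(y)>2$.

For the second statement, $\mu=66/17$ and
\[
h'(1/2)=\frac{14}{17}\cdot\frac94+\frac3{17}\cdot\frac12=\frac\mu2 .
\]
So $x=1/2$ maximizes $\Psi(x,1/2)$. At this point $\psi_8=-5/64$, and $F(1/2)=2-15/1088$.
\end{proof}

\subsection{Minimum Degree Three and the 3-Core}

\begin{lemma}\label{lem:test}
Let $p_k=\Pr[D=k]$. The distribution $D$ is ample if
\begin{equation}\label{eq:test}
p_4+\tfrac54p_5+p_6>\tfrac16\sum_{k\ge8}\bigl(k(k-7)+1\bigr)p_k .
\end{equation}
\end{lemma}
\begin{proof}
Let $x+y=1$ and $z=\min(x,y)>0$. Since $w\ge z/2$, \eqref{eq:psi} gives $\psi_4,\psi_6\ge z^2$, $\psi_5\ge\frac54z^2$ and $\psi_7\ge0$. For $k\ge8$ write
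\[
\psi_k=kz^2-\E(\Bin(k,z)-2)^+-2z^k-kz^{k-1}(1-z).
\]
Every integer $j\ge0$ satisfies $(j-2)^+\le j(j-1)/6$, so the expectation is at most $k(k-1)z^2/6$. The last two subtracted terms add up to at most $(k+2)2^{2-k}z^2\le z^2/6$. Hence $\psi_k\ge-(k(k-7)+1)z^2/6$, and $\E[\psi_D]>0$.
\end{proof}

\begin{corollary}\label{cor:core}
For every $c>3/2$, the graph $G^{\delta\ge3}_{n,(c+o(1))n}$ is a.a.s.\ Hamiltonian. For every constant $c'$ above the threshold for the emergence of the $3$-core, the $3$-core of $G(n,c'/n)$ is a.a.s.\ Hamiltonian.
\end{corollary}
\begin{proof}
Given its degrees, the first graph is uniform. Its degree distribution and its second moment converge in probability to those of a Poisson variable conditioned to be at least three, with the parameter $\lambda$ for which the mean is $2c$; see~\cite{BCFF,Frieze}. So $p_k$ is proportional to $\lambda^k/k!$.

Insert these weights into \eqref{eq:test} and divide by $\lambda^7$. The left side then decreases in $\lambda$ and the right side increases. For the weights $5^k/k!$, the left side of \eqref{eq:test} exceeds $80$ and the right side is below $65$. So $D$ is ample for all $\lambda\le5$, which covers $3/2<c\le2.74$. Larger values of $c$ are covered by the theorem of Anastos and Frieze~\cite{AF}, which gives Hamiltonicity for $c>2.662\ldots$.

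Above its threshold, the $3$-core has linear size and its edge density converges to a constant greater than $3/2$. Given its vertex set and its number of edges, it is a uniform graph of minimum degree at least three~\cite{PSW}. The second statement follows.
\end{proof}

\subsection{Power Laws}

Let $p_k$ be proportional to $k^{-\alpha}$ for $k\ge3$. The variance is finite for $\alpha>3$, so Theorem~\ref{thm:main} applies in this range.

\begin{corollary}
This distribution is ample for $\alpha\ge5$. For $2<\alpha<3$, a configuration multigraph whose degree distribution and mean degree converge to those of $D$ is a.a.s.\ not Hamiltonian.
\end{corollary}
\begin{proof}
As above, it suffices to check \eqref{eq:test} for the weights $k^{-5}$. The left side exceeds $0.0015$. The right side is at most $\frac16\int_{7.5}^\infty s^{-3}\,ds<0.0015$.

Let $2<\alpha<3$. For small $y$ we have $\mu y-h(y)=\E(\Bin(D,y)-2)^+\ge cy^{\alpha-1}$ with a constant $c>0$. Also $h(1-u)\le2-2p_3u^2$. Hence
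\[
F(y)\le2+\frac{\mu^2y^2}{8p_3}-cy^{\alpha-1}<2
\]
for small $y$. The claim follows from Proposition~\ref{prop:cavity}, which needs only a finite mean.
\end{proof}

\section{Conclusion}

For minimum degree three and finite variance, and outside one boundary case, the only obstacle to a Hamilton cycle is the absence of an almost spanning subgraph of maximum degree two. Since this obstacle can be read off from the degree distribution, both conjectures from the introduction reduce to inequalities in one variable.

Several questions remain open. We do not treat distributions for which $F$ has minimum $2$ and attains it in the interior; there we expect the answer to depend on more than the limit $D$. Our positive result does not cover infinite variance, where the core is no longer bounded. Our error probability tends to zero without an explicit rate, so we do not show that the $3$-core is Hamiltonian at the exact moment it appears in the random graph process. Finally, the algorithm succeeds a.a.s., and we do not obtain a bound on the expected time of the kind known for first-order properties.

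\end{document}
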